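\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.1cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincor}{Corollary}

\begin{document}
\title{Gaps and Local Statistics of Square-Free Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that square-free numbers have the expected density, and the expected correlations of all orders, in every interval $(x,x+x^\theta]$ with $\theta>\frac{2-\sqrt2}{4}=0.14644\ldots$, as $x\to\infty$. This implies that the gaps between square-free numbers up to $x$ are $\mathcal O(x^{0.1465})$. The best exponent known before was $0.19997\ldots$. For $k$-free numbers we replace the exponent $\frac1{2k+1}$ by one smaller than $\frac1{4k-2}$.
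\end{abstract}

\noindent{\bf Keywords:} square-free numbers, $k$-free numbers, short intervals, correlation functions, integer points near curves, determinant method. {\bf MSC}: 11N25, 11P21, 37A44.

\section*{Introduction and Notations}
Let $k\geq2$. A positive integer is called \emph{$k$-free} when it is not a multiple of the $k$-th power of any prime. We write $\mu_k$ for the indicator of these integers. In terms of the M\"obius function $\mu$,
\begin{equation}\label{mobius}
\mu_k(n)=\sum_{d^k|n}\mu(d),
\end{equation}
and $\mu_2=\mu^2$ is the indicator of the square-free numbers.

The statistics of $\mu^2$ on a long interval $[1,N]$ are completely understood. They are described by a shift-invariant measure $\Pi$ on $\{0,1\}^\Z$, and F.~Cellarosi and Ya.G.~Sinai \cite{CS} identified the resulting dynamical system with a translation on $\prod_p\Z/p^2\Z$; see also P.~Sarnak \cite{Sarnak}. However, the convergence to $\Pi$ is not uniform along the sequence, since the Chinese Remainder Theorem produces arbitrarily long blocks of zeros. One is led to ask how long a block starting at $x$ has to be in order to be typical for $\Pi$, \emph{whatever $x$ is}. The simplest case of this question is the classical problem of the gaps between square-free numbers.

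\subsection{Notations}
The letter $p$ is reserved for primes, and $x$ is a large real number. The notations $A=\mathcal O(B)$, $A\ll B$ and $B\gg A$ are equivalent, and $A\asymp B$ means $A\ll B\ll A$. Implied constants may always depend on $k$, on the exponent $\theta$, and on the shifts $h_i$ introduced below. Any other dependence is shown by a subscript. We write $|J|$ for the length of an interval $J$, and $|S|$ for the cardinality of a finite set $S$. By an \emph{irreducible polynomial} we mean a non-constant irreducible element of $\Z[a,d]$. Such a polynomial has coprime coefficients and is irreducible over $\Q$.

\section{Formulation of the results}\label{sec-results}

\subsection{Gaps}
P.~Erd\H os \cite{Erdos} showed that there are gaps of size $\gg\log x/\log\log x$ between square-free numbers up to $x$. It is conjectured that all gaps are $\mathcal O_\eps(x^\eps)$, and A.~Granville \cite{Granville} derived this from the $abc$ conjecture. Unconditional bounds of the form $x^{\theta+\eps}$ were found by E.~Fogels \cite{Fogels} with $\theta=2/5$, by K.F.~Roth \cite{Roth} with $\theta=3/13$, and by H.-E.~Richert \cite{Richert} with $\theta=2/9$. After several further refinements, M.~Filaseta and O.~Trifonov \cite{FT} reached $\theta=1/5$ in 1992. Their exponent stood until the work of M.~Pandey \cite{Pandey1,Pandey2}, who obtained
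\[
\theta=\frac15-\frac{2}{90935}=0.199978\ldots
\]
together with an asymptotic formula. For $k$-free numbers, H.~Halberstam and K.F.~Roth \cite{HR} obtained $\theta=\frac1{2k}$, and O.~Trifonov \cite{Trifonov} obtained $\theta=\frac1{2k+1}$. To our knowledge the latter has not been improved for any $k\geq3$.

The exponent in this paper is the smaller root of the equation $\theta(1-\theta)=\frac1{4k}$, namely
\begin{equation}\label{thetak}
\theta_k=\frac12\left(1-\sqrt{1-\frac1k}\,\right)=\frac{1}{2k+2\sqrt{k^2-k}}<\frac1{4k-2}.
\end{equation}
Its first values, rounded to five decimal places, are as follows.
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|}
\hline
$k$&2&3&4&5&$k\to\infty$\\
\hline
\cite{Pandey2,Trifonov}&0.19998&0.14286&0.11111&0.09091&$\sim 1/(2k)$\\
\hline
$\theta_k$&0.14645&0.09175&0.06699&0.05279&$\sim 1/(4k)$\\
\hline
\end{tabular}
\end{center}

\subsection{Correlation functions in short intervals}
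Let $r\geq0$ and let $0=h_0<h_1<\ldots<h_r$ be integers. Denote by $A_p$ the number of residue classes modulo $p^k$ occupied by $h_0,\ldots,h_r$. By a theorem of L.~Mirsky \cite{Mirsky}, the mean value of $\mu_k(n+h_0)\cdots\mu_k(n+h_r)$ over $n\leq N$ tends to
\begin{equation}\label{mirsky}
c^{(k)}_{r+1}(h_1,\ldots,h_r)=\prod_p\left(1-\frac{A_p}{p^k}\right).
\end{equation}
Let $T$ be the shift on $\{0,1\}^\Z$. The measure $\Pi$ is the $T$-invariant probability measure that gives mass $c^{(2)}_{r+1}(h_1,\ldots,h_r)$ to the set of sequences having a $1$ at each of the places $h_0,\ldots,h_r$. We regard $\mu^2$ as a point of $\{0,1\}^\Z$ by setting $\mu^2(n)=0$ for $n\leq0$. Our main result is the following.

\begin{maintheorem}
Let $k\geq2$ and $\theta_k<\theta\leq1$.
\begin{itemize}
\item[(i)] For every $r\geq 0$ and $0=h_0<h_1<\ldots<h_r$ there exists $\eta>0$ such that
\[
\frac1H\sum_{x<n\leq x+H}\mu_k(n+h_0)\cdots\mu_k(n+h_r)=c^{(k)}_{r+1}(h_1,\ldots,h_r)+\mathcal O(x^{-\eta}),
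\]
uniformly for $x^\theta\leq H\leq x$. In particular, the interval $(x,x+H]$ contains $H/\zeta(k)+\mathcal O(Hx^{-\eta})$ integers that are $k$-free.
\item[(ii)] Let $k=2$. For every continuous function $\varphi$ on $\{0,1\}^\Z$,
\[
\frac1H\sum_{x<n\leq x+H}\varphi(T^n\mu^2)\longrightarrow\int\varphi\,\mathrm d\Pi\hspace{.5cm}\mbox{as $x\to\infty$},
\]
uniformly for $x^\theta\leq H\leq x$.
\end{itemize}
\end{maintheorem}

\begin{maincor}
If $q<q'$ are consecutive $k$-free numbers, then $q'-q\ll_\eps q^{\theta_k+\eps}$ for every $\eps>0$. For square-free numbers,
\[
q'-q\ll_\eps q^{\frac{2-\sqrt2}{4}+\eps}.
\]
\end{maincor}

These results are unconditional. The conjecture that $\theta_k$ can be replaced by $0$ remains open.

\subsection{Integer points near a curve}
As in the earlier works, the difficulty lies in the terms of (\ref{mobius}) with $d$ larger than the length of the interval. We control them by the following

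\begin{theorem}\label{thm-count}
Let $k\geq2$, $0<\theta\leq\frac12$ and $\eps>0$. For every $D\geq x^\theta$,
\[
\left|\left\{(a,d)\in\Z^2:\ D\leq d\leq2D,\ \ x\leq ad^k\leq x+x^\theta\right\}\right|\ll_\eps x^{\frac1{4k(1-\theta)}+\eps}.
\]
\end{theorem}

The proofs in \cite{FT,Pandey1,Trifonov} rest on explicit differencing identities of low degree. We use auxiliary polynomials of large degree instead, in three steps. First we cut $[D,2D]$ into about $x^{1/(4k(1-\theta))}$ pieces. Over each piece we find an irreducible polynomial $G(a,d)$ that is smaller than $1$ in absolute value on the strip $x\leq ad^k\leq x+x^\theta$, and hence vanishes at all its integer points. This alone does not give Theorem \ref{thm-count}, because the curve $G=0$ may carry many points. In the second step we enlarge each piece as long as such a polynomial exists, so that in the end the maximum of $|G|$ is of order $1$. In the third step we prove a bound for the number of points on $G=0$ which exploits this normalization. It shows that a curve with many points occupies a proportionally long part of $[D,2D]$, so that nothing is lost.

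Let us indicate what is borrowed. The first step is a form of the determinant method of E.~Bombieri and J.~Pila \cite{BP}. That method was adapted to points near curves by M.N.~Huxley \cite{Huxley} and D.R.~Heath-Brown \cite{HB12}; for its use in other problems on power-free numbers see also \cite{Reuss,OAI}. For a single integer in place of an interval, the exponent $\frac1{4k}$ appears in the algorithm of D.~Harvey and M.~Hittmeir \cite{HH} for finding $k$-th power divisors, which builds on the lattice methods of \cite{Coppersmith,BDH}. The principle that rich curves keep other points away comes from the theory of major arcs, see M.N.~Huxley and P.~Sargos \cite{HS}. In the third step we use the $p$-adic determinants of D.R.~Heath-Brown \cite{HB02}, and an induction on volumes familiar from the arithmetic Hilbert--Samuel theorem \cite{AB}. That the size of a defining equation can improve a point count was observed by J.~Ellenberg and A.~Venkatesh \cite{EV}. The new ingredients are Proposition \ref{prop-curve} and its combination with the covering argument of Section \ref{sec-major}.

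The paper is arranged as follows. In Section \ref{sec-reduction} we deduce the Main Theorem from Theorem \ref{thm-count}. Section \ref{sec-norms} introduces the norms of polynomials on thin strips; two elementary lemmata stated there are proven in Appendix \ref{appendix}. In Section \ref{sec-volume} we estimate the volume of the unit ball of these norms and construct the auxiliary polynomials. The same estimate is used in Section \ref{sec-curve} to count points on one curve. Section \ref{sec-major} completes the proof of Theorem \ref{thm-count}.

\section{The contribution of large divisors}\label{sec-reduction}
In this section we assume Theorem \ref{thm-count} and fix $\theta_k<\theta\leq1$. The deduction follows standard lines.

\begin{lem}\label{lem-tail}
There exists $\eta_0>0$ such that, for $x^\theta\leq H\leq2x$ and $z\geq1$,
\[
\sum_{x<n\leq x+H}\left|\{d>z:\ d^k|n\}\right|\ll \frac Hz+Hx^{-\eta_0}.
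\]
\end{lem}
\begin{proof}
Choose $\theta'$ with $\theta_k<\theta'<\min(\theta,\frac12)$. By the definition of $\theta_k$, the number $\kappa'=\frac1{4k(1-\theta')}$ is smaller than $\theta'$. Let $y=(3x)^{\theta'}$. The divisors $d\leq y$ contribute at most
\[
\sum_{z<d\leq y}\left(\frac H{d^k}+1\right)\ll\frac Hz+Hx^{\theta'-\theta}.
\]
To treat the others, we cover $(x,x+H]$ by $\mathcal O(Hx^{-\theta'})$ intervals $[x_1,x_1+x_1^{\theta'}]$ with $x\leq x_1\leq3x$, and we cover the range of $d$ by $\mathcal O(\log x)$ intervals $[D,2D]$ with $D\geq y\geq x_1^{\theta'}$. By Theorem \ref{thm-count} their contribution is $\ll_\eps Hx^{\kappa'-\theta'+\eps}\log x$. It is enough to take $\eps=(\theta'-\kappa')/2$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let
\[
f_z(n)=\sum_{d\leq z,\ d^k|n}\mu(d).
\]
Then $|\mu_k(n)-f_z(n)|\leq|\{d>z:\,d^k|n\}|$, and $f_z(n)\ll_\eps n^\eps$ by the divisor bound. For $x<n\leq x+H$ all the numbers $n+h_i$ lie in $(x,x+2H]$. Replacing one factor at a time and using Lemma \ref{lem-tail}, we get
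\begin{equation}\label{truncation}
\sum_{x<n\leq x+H}\prod_{i=0}^r\mu_k(n+h_i)=\sum_{x<n\leq x+H}\prod_{i=0}^rf_z(n+h_i)+\mathcal O_\eps\!\left(Hx^\eps(z^{-1}+x^{-\eta_0})\right).
\end{equation}
Let $\chi(d_0,\ldots,d_r)$ be $1$ if the congruences $n\equiv-h_i\pmod{d_i^k}$, $0\leq i\leq r$, are compatible, and $0$ otherwise. The sum in the rhs of (\ref{truncation}) equals
\begin{equation}\label{series}
H\sum_{d_0,\ldots,d_r\leq z}\frac{\mu(d_0)\cdots\mu(d_r)\,\chi(d_0,\ldots,d_r)}{\operatorname{lcm}(d_0,\ldots,d_r)^k}+\mathcal O(z^{r+1}).
\end{equation}
There are $\mathcal O(q^{1/2})$ tuples with least common multiple $q$. Hence the series in (\ref{series}), extended to all tuples, converges absolutely, and the added terms contribute $\mathcal O(z^{-1/2})$ to it. The complete series is an Euler product. Its factor at $p$ is $1+p^{-k}\sum_I(-1)^{|I|}$, where $I$ runs over the non-empty subsets of $\{0,\ldots,r\}$ for which the $h_i$, $i\in I$, are all congruent modulo $p^k$. Each occupied class contributes $-1$ to this sum, so the product is (\ref{mirsky}). We obtain part (i) by choosing $z=x^{\theta/(2r+2)}$ and $\eps$ small.

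Part (i) gives part (ii) when $\varphi$ is a product of finitely many coordinates. Such products, together with the constants, span a dense subspace of the continuous functions, and part (ii) follows.
\end{proof}

\begin{remark}
The spectrum found in \cite{CS} can also be read off from every short block. Let $k=2$, let $x^\theta\leq H\leq x$, and fix $\lambda$ with $|\lambda|=1$. We apply Lemma \ref{lem-tail} with $z$ fixed, and then let $z\to\infty$. This gives
\[
\lim_{x\to\infty}\frac1H\sum_{x<n\leq x+H}\lambda^{-n}\mu^2(n)=\sum_{d:\ \lambda^{d^2}=1}\frac{\mu(d)}{d^2}.
\]
The rhs equals $\frac6{\pi^2}\prod_{p|q}\frac{-1}{p^2-1}$ if $\lambda$ is a root of unity of cube-free order $q$, and it vanishes otherwise.
\end{remark}

\section{Polynomials on thin strips}\label{sec-norms}
From now on $k,\theta,x,D$ are as in Theorem \ref{thm-count}. We set
\[
H=x^\theta,\hspace{.6cm}\ell=1-\theta,\hspace{.6cm}\kappa=\frac1{4k\ell},\hspace{.6cm}D=x^\delta,\hspace{.6cm}\alpha=1-k\delta,
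\]
so that the points to be counted have $a\asymp x^\alpha$ and $d\asymp x^\delta$.

Since $D\geq H$, each $d$ occurs in at most two of these points. Each $a$ occurs in at most one, because $(d+1)^k-d^k>D$. The number of points is therefore $\mathcal O(x^{\min(\alpha,\delta)})$. As $\kappa>\frac1{4k}$, we may assume that
\begin{equation}\label{range}
\frac1{4k}\leq\alpha<1,\hspace{1cm}\frac1{4k}\leq\delta<\frac1k.
\end{equation}
All estimates below are uniform in this range. From $k\alpha\delta=\alpha(1-\alpha)$ and $\delta\geq\theta$ we have
\begin{equation}\label{basic}
\frac{\alpha\delta}{\ell}\leq\kappa\leq\frac14,\hspace{1cm}\alpha+\delta=1-(k-1)\delta\leq\ell.
\end{equation}

\begin{defin}
An \emph{arc} is a closed interval $J\subseteq[D,2D]$ of length $Dx^{-m}$, where $0\leq m\leq1$. We write $m=m(J)$ and
\begin{equation}\label{rho}
\rho=\rho(J)=\sqrt{\frac{m\ell}{\alpha\delta}}.
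\end{equation}
The \emph{strip} over $J$ is
\[
R(J)=\{(a,d)\in\R^2:\ d\in J,\ \ x\leq ad^k\leq x+H\}.
\]
We set $N(J)=|R(J)\cap\Z^2|$, and $\|F\|_J=\max_{R(J)}|F|$ for $F\in\R[a,d]$.
\end{defin}

Our task is to estimate $N([D,2D])$. Notice that a polynomial $F\in\Z[a,d]$ with $\|F\|_J<1$ vanishes on $R(J)\cap\Z^2$.

The \emph{weight} of the monomial $a^id^j$ is $\alpha i+\delta j$. The weight of a non-zero polynomial is the largest weight of its monomials, and the weight of a product is the sum of the weights of the factors. Let $V_Y$ be the real vector space spanned by the monomials of weight at most $Y$. By (\ref{range}), its elements have degree at most $4kY$, and
\begin{equation}\label{dimension}
\dim V_Y=\frac{Y^2}{2\alpha\delta}+\mathcal O(Y+1)\hspace{.5cm}\mbox{for $Y\geq0$}.
\end{equation}
The next two lemmata are proven in Appendix \ref{appendix}.

\begin{lem}\label{lem-norms}
Let $J$ be an arc, let $Y\geq 1$, and let $F,G\in V_Y$.
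\begin{itemize}
\item[(i)] $\|FG\|_J\gg_Y\|F\|_J\|G\|_J$.
\item[(ii)] If $J'\supseteq J$ is an arc with $|J'|\leq2|J|$, then $\|F\|_{J'}\ll_Y\|F\|_J$.
\item[(iii)] If $\|F\|_J\leq1$, then the coefficients of $F$ are at most $x^{\mathcal O_Y(1)}$ in absolute value.
\end{itemize}
\end{lem}

\begin{lem}\label{lem-fewnomial}
Let $S$ be a non-empty set of integers in $[-E,E]$, and let $g(z)=\sum_{s\in S}b_sz^s$ with $b_s\in\R$. For every interval $I\subseteq[1,2]$ of positive length,
\[
\sup_I|g|\gg_E|I|^{|S|-1}\max_{s\in S}|b_s|.
\]
\end{lem}

We use the second one to show that an integer polynomial cannot be small over a long arc.

\begin{prop}\label{prop-short}
Let $J$ be an arc, let $Y\geq1$, and let $F\in V_Y\cap\Z[a,d]$ be non-zero with $\|F\|_J<1$. Then
\begin{equation}\label{short1}
\rho(J)^2\geq\ell-\mathcal O_Y(1/\log x).
\end{equation}
If moreover $F=qa+Q(d)$, where $q$ is a non-zero integer, then
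\begin{equation}\label{short2}
\rho(J)^2\geq1-\mathcal O_Y(1/\log x).
\end{equation}
\end{prop}
\begin{proof}
We may assume that $x$ is large in terms of $Y$. Write $F=\sum F_{ij}a^id^j$. For an integer $n\in[x,x+H]$ consider the restriction of $F$ to the curve $ad^k=n$:
\[
f(d)=F(nd^{-k},d)=\sum_sc_sd^s,\hspace{1cm}c_s=\sum_{j-ki=s}F_{ij}n^i\in\Z.
\]
At least one $c_s$ is a non-zero polynomial in $n$ of degree $\mathcal O(Y)$, so we can choose $n$ such that the set $S=\{s:\,c_s\neq0\}$ is not empty. Since $|f|<1$ on $J$, the function $f$ is not constant, i.e. $S\neq\{0\}$.

If $s<0$, then every $i$ in the sum defining $c_s$ satisfies $i\geq|s|/k$, and so $n^{\lceil|s|/k\rceil}$ divides $c_s$. For $s\in S$ we thus have
\[
|c_s|D^s\geq\begin{cases}x^{\delta s},&\mbox{if $s\geq0$};\\ x^{|s|/k-\delta|s|}=x^{\alpha|s|/k},&\mbox{if $s<0$}.\end{cases}
\]
Define $\tau$ by $x^\tau=\max_{s\in S}|c_s|D^s$. Then $\tau\geq\min(\delta,\alpha/k)\gg1$ and $S\subseteq[-k\tau/\alpha,\tau/\delta]$. Consequently
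\begin{equation}\label{support}
|S|-1\leq\frac{k\tau}\alpha+\frac\tau\delta=\frac{\tau}{\alpha\delta}.
\end{equation}
Lemma \ref{lem-fewnomial}, applied to $g(z)=f(Dz)$ on an interval of length $x^{-m}$, gives
\begin{equation}\label{lower}
1>\|F\|_J\gg_Yx^{\tau-m(|S|-1)}.
\end{equation}
By (\ref{support}) and (\ref{lower}), $\frac m{\alpha\delta}\geq1-\mathcal O_Y(1/\log x)$, which is (\ref{short1}).

If $F=qa+Q(d)$, then $-k\in S$, so $\tau\geq\alpha$, and $S$ has no other negative element. Using (\ref{basic}) we can improve (\ref{support}) to
\[
|S|-1\leq1+\frac\tau\delta\leq\frac\tau\alpha+\frac\tau\delta\leq\frac{\tau\ell}{\alpha\delta}.
\]
Now (\ref{lower}) yields (\ref{short2}).
\end{proof}

\section{The volume of the unit ball}\label{sec-volume}
We identify a polynomial in $V_Y$ with the vector of its coefficients, and denote by $\vol$ the Lebesgue measure in these coordinates. The lattice $V_Y\cap\Z[a,d]$ has covolume $1$. Since $\|\cdot\|_J$ is a norm, the set
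\[
B_Y(J)=\{F\in V_Y:\ \|F\|_J\leq1\}
\]
is a symmetric convex body. The following estimate explains the role of $\rho$.

\begin{prop}\label{prop-volume}
There is a constant $C$, depending only on $k$, such that for every $Y\geq1$ and every arc $J$ with $m(J)>0$,
\[
\vol B_Y(J)\gg_Yx^{\frac{(\rho-1)Y^3}{3\alpha\delta}-CY^2}.
\]
\end{prop}
\begin{proof}
Let $\nu=\dim V_Y$ and let $d_0$ be the left endpoint of $J$. We introduce coordinates $u,v$ on $R(J)$ by
\[
d=d_0(1+u),\hspace{.6cm}ad^k=x(1+v),\hspace{1cm}0\leq u\leq x^{-m},\hspace{.4cm}0\leq v\leq x^{-\ell}.
\]
For $F=\sum F_{ij}a^id^j\in V_Y$ we have
\begin{equation}\label{uv}
F=\sum_{i,j}b_{ij}(1+u)^{j-ki}(1+v)^i,\hspace{.6cm}\mbox{where}\hspace{.3cm}b_{ij}=x^id_0^{\,j-ki}F_{ij}.
\end{equation}
Here $x^id_0^{\,j-ki}\asymp_Yx^{\alpha i+\delta j}$. The map $(F_{ij})\mapsto b=(b_{ij})\in\R^\nu$ therefore has determinant $\asymp_Yx^W$, where, by (\ref{dimension}),
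\begin{equation}\label{W}
W=\sum_{\alpha i+\delta j\leq Y}(\alpha i+\delta j)=\int_0^Y(\nu-\dim V_y)\,\mathrm dy=\frac{Y^3}{3\alpha\delta}+\mathcal O(Y^2).
\end{equation}

Let us list all the monomials $u^ev^f$ as $M_1,M_2,\ldots$ in such a way that the corresponding numbers $me+\ell f$ form a non-decreasing sequence $z_1\leq z_2\leq\ldots$. Then $|M_s|\leq x^{-z_s}$ on $R(J)$. The monomials $M_1,\ldots,M_\nu$ have $e,f<\nu$. Expanding the two factors in (\ref{uv}) by Taylor's formula, with remainders $\mathcal O_Y(u^\nu)$ and $\mathcal O_Y(v^\nu)$, we obtain on $R(J)$
\begin{equation}\label{taylor}
F=\sum_{s=1}^\nu L_s(b)M_s+\mathcal O_Y\!\left(|b|\,x^{-z_\nu}\right).
\end{equation}
The $L_s$ are linear forms with coefficients $\mathcal O_Y(1)$, and $|b|$ is the Euclidean norm.

There is an orthonormal basis $\mathbf e_1,\ldots,\mathbf e_\nu$ of $\R^\nu$ such that $L_1,\ldots,L_{s-1}$ vanish at $\mathbf e_s$ for every $s$. Indeed, if we choose the vectors in the order $\mathbf e_\nu,\mathbf e_{\nu-1},\ldots$, each one has to satisfy only $\nu-1$ homogeneous linear conditions. By (\ref{taylor}), the polynomial corresponding to $b=\mathbf e_s$ has norm $\ll_Yx^{-z_s}$. Hence, in the coordinates $b$, the body $B_Y(J)$ contains a rectangular box with sides $\gg_Yx^{z_s}$, $1\leq s\leq\nu$, and
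\begin{equation}\label{volZW}
\vol B_Y(J)\gg_Yx^{z_1+\ldots+z_\nu-W}.
\end{equation}

Comparing areas, we see that at most $(z+m+\ell)^2/(2m\ell)$ pairs $e,f\geq0$ satisfy $me+\ell f\leq z$. Therefore $z_s\geq\sqrt{2m\ell s}-2$ and, by (\ref{dimension}),
\begin{equation}\label{Z}
z_1+\ldots+z_\nu\geq\frac23\sqrt{2m\ell}\;\nu^{3/2}-2\nu=\frac{\rho Y^3}{3\alpha\delta}+\mathcal O(Y^2).
\end{equation}
The constants implied in (\ref{W}) and (\ref{Z}) depend only on $k$, and the proposition follows from (\ref{volZW}).
\end{proof}

\begin{cor}\label{cor-small}
For every $0<\eps\leq\frac12$ there exists $Y_0=Y_0(k,\eps)\geq1$ with the following property. If $x$ is large enough and $J$ is an arc with $m(J)\geq\kappa+\eps$, then some irreducible polynomial $G\in V_{Y_0}$ satisfies $\|G\|_J<1$.
\end{cor}
\begin{proof}
By (\ref{basic}), $\rho^2\geq m/\kappa\geq1+4\eps$, so that $\rho\geq1+\eps$. Choose $Y_0$ with $\eps Y_0^3-CY_0^2\geq1$. Since $3\alpha\delta<1$, Proposition \ref{prop-volume} gives $\vol B_{Y_0}(J)\gg_\eps x$. By Minkowski's convex body theorem there is a non-zero $F\in V_{Y_0}\cap\Z[a,d]$ with
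\[
\|F\|_J\ll_\eps x^{-1/\dim V_{Y_0}}.
\]
Write $F$ as a non-zero integer times a product of at most $4kY_0$ irreducible polynomials. They all belong to $V_{Y_0}$. If none of them had norm less than $1$, Lemma \ref{lem-norms}(i) would give $\|F\|_J\gg_\eps1$, which is false for large $x$.
\end{proof}

\section{Integer points on an auxiliary curve}\label{sec-curve}
We now use Proposition \ref{prop-volume} a second time, mainly for arcs with $\rho<1$. If a curve $G=0$ with $\|G\|_J\asymp1$ had too many integer points in the strip, the body $B_Y(J)$ would be too small.

\begin{prop}\label{prop-curve}
Let $Y\geq1$ and $0<c,\eps<1$. Let $J$ be an arc with $m(J)>0$, and let $G$ be an irreducible polynomial of weight $t\leq Y$, of positive degree in $a$, such that $c\leq\|G\|_J<1$. Then
\[
N(J)\ll_{Y,c,\eps}x^{\sigma+\eps},\hspace{.6cm}\mbox{where}\hspace{.3cm}\sigma=\frac{2\alpha\delta}{t}\max(0,1-\rho).
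\]
\end{prop}
\begin{proof}
We may assume that $x$ is large in terms of $Y,c,\eps$. Notice that $t\geq\alpha\geq\frac1{4k}$, and so $\sigma\leq1$. Every integer point of $R(J)$ lies on the curve $G=0$.

\medskip\noindent\emph{Step 1: reduction to one residue class.}
The polynomial $G_a=\partial G/\partial a$ is non-zero and coprime to $G$. By B\'ezout's theorem it vanishes at $\mathcal O_Y(1)$ points of the curve, which we discard. At each remaining integer point $P\in R(J)$ we have $0<|G_a(P)|\leq x^{C_1}$ with $C_1=\mathcal O_Y(1)$, by Lemma \ref{lem-norms}(iii). Choose $\lfloor C_1/\eps\rfloor+1$ distinct primes in $[x^{\sigma+\eps},2x^{\sigma+\eps}]$. Their product exceeds $x^{C_1}$, so for each $P$ one of them does not divide $G_a(P)$.

Fix one of these primes $p$. There are $\mathcal O_Y(p)$ classes $(a,d)$ modulo $p$ on which $G\equiv0$ and $G_a\not\equiv0$, because for given $d$ the residue $a$ must be a simple root of a polynomial of bounded degree. Let $\mathcal S$ be the set of integer points of $R(J)$ in one such class. It is enough to prove that
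\begin{equation}\label{claim}
|\mathcal S|\leq(4kY)^2L,
\end{equation}
where $L\geq4k$ is an integer, depending only on $k,Y,\eps$, to be chosen in Step 4. Suppose that (\ref{claim}) fails.

\medskip\noindent\emph{Step 2: a large determinant.}
For $0\leq j\leq L$ let $\Gamma_j=V_{jt}\cap\Z[a,d]$. Let $1\leq j\leq L$. By Gauss's lemma and the additivity of weights, $G\Gamma_{j-1}$ is exactly the set of elements of $\Gamma_j$ that are divisible by $G$ in $\Q[a,d]$. In particular $\Gamma_j/G\Gamma_{j-1}$ is torsion-free, and we can write
\begin{equation}\label{splitting}
\Gamma_j=G\Gamma_{j-1}\oplus\Z F_1\oplus\ldots\oplus\Z F_s,\hspace{1cm}s=s_j=\dim V_{jt}-\dim V_{(j-1)t}.
\end{equation}
A non-trivial rational combination of $F_1,\ldots,F_s$ is coprime to $G$ and has degree at most $4kYL$. By B\'ezout's theorem and the failure of (\ref{claim}), it cannot vanish on all of $\mathcal S$. Hence there are points $P_1,\ldots,P_s\in\mathcal S$ such that the integer
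\[
\Delta=\det\big(F_i(P_l)\big)_{1\leq i,l\leq s}
\]
is not zero.

We show, as in \cite{HB02}, that $\Delta$ is divisible by a high power of $p$. Write $P_l=(a_l,d_l)$ and $\xi_l=d_l-d_1\in p\Z$. Since $G(P_1)=0$ and $p\nmid G_a(P_1)$, there is a formal power series $\psi\in\Z_p[[\xi]]$ with $\psi(0)=a_1$ and $G(\psi(\xi),d_1+\xi)=0$. Both $a_l$ and $\psi(\xi_l)$ are roots of $G(\,\cdot\,,d_l)$ congruent to $a_1$ modulo $p$, so they coincide by Hensel's lemma. Thus $F_i(P_l)=f_i(\xi_l)$ for certain $f_i\in\Z_p[[\xi]]$. By multilinearity, $\Delta$ is a convergent combination, with coefficients in $\Z_p$, of determinants $\det(\xi_l^{e_i})$ with distinct exponents $e_1,\ldots,e_s\geq0$. Each of these is divisible by $p^{0+1+\ldots+(s-1)}$. Therefore
\begin{equation}\label{Delta}
|\Delta|\geq p^{s(s-1)/2}.
\end{equation}

\medskip\noindent\emph{Step 3: a recursion for the volumes.}
Every $F\in V_{jt}$ is uniquely of the form
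\[
F=GF'+y_1F_1+\ldots+y_sF_s,\hspace{1cm}F'\in V_{(j-1)t},\hspace{.3cm}y\in\R^s,
\]
and by (\ref{splitting}) the map $(F',y)\mapsto F$ preserves volume. Suppose that $F\in B_{jt}(J)$. Evaluating at $P_l$ we get $|\sum_iy_iF_i(P_l)|\leq1$ for $1\leq l\leq s$. Hence $y$ lies in a parallelepiped of volume $2^s/|\Delta|$.

If two elements of $B_{jt}(J)$ correspond to $(F',y)$ and $(F'',y)$, with the same $y$, then $\|G(F'-F'')\|_J\leq2$. Since $\|G\|_J\geq c$, Lemma \ref{lem-norms}(i) gives $\|F'-F''\|_J\ll_{Y,c,L}1$. For fixed $y$, the admissible $F'$ thus lie in a translate of a bounded dilate of $B_{(j-1)t}(J)$. Fubini's theorem and (\ref{Delta}) yield
\[
\vol B_{jt}(J)\ll_{Y,c,L}p^{-s_j(s_j-1)/2}\vol B_{(j-1)t}(J).
\]
The space $V_0$ consists of the constants, and $\vol B_0(J)=2$. Iterating, we obtain
\begin{equation}\label{vol-upper}
\vol B_{Lt}(J)\ll_{Y,c,L}x^{-(\sigma+\eps)\sum_{j=1}^Ls_j(s_j-1)/2}.
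\end{equation}

\medskip\noindent\emph{Step 4: comparison with the lower bound.}
Let $a^ed^f$ be a monomial of weight $t$. Then $s_j$ is the number of monomials of weight at most $jt$ that are not divisible by $a^ed^f$, i.e. that have degree less than $e$ in $a$ or less than $f$ in $d$. Hence
\[
s_j=e\,\frac{jt}{\delta}+f\,\frac{jt}\alpha+\mathcal O_Y(1)=\frac{jt^2}{\alpha\delta}+\mathcal O_Y(1),\hspace{1cm}\sum_{j=1}^L\frac{s_j(s_j-1)}2=\frac{L^3t^4}{6\alpha^2\delta^2}+\mathcal O_Y(L^2).
\]
Comparing (\ref{vol-upper}) with Proposition \ref{prop-volume}, applied with $Lt\geq1$ in place of $Y$, we get
\[
(\sigma+\eps)\frac{L^3t^4}{6\alpha^2\delta^2}\leq\frac{(1-\rho)L^3t^3}{3\alpha\delta}+\mathcal O_Y(L^2)+\mathcal O_{Y,c,L}\!\left(\frac1{\log x}\right).
\]
In other words,
\[
\sigma+\eps\leq\frac{2\alpha\delta}{t}(1-\rho)+\mathcal O_Y\!\left(\frac1L\right)+\mathcal O_{Y,c,L}\!\left(\frac1{\log x}\right).
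\]
The first term in the rhs is at most $\sigma$. We choose $L$ so that the second term is at most $\eps/2$. For large $x$ this is a contradiction, and (\ref{claim}) is proven.
\end{proof}

\section{Major arcs and the proof of Theorem \ref{thm-count}}\label{sec-major}
Fix $0<\eps\leq\frac12$, let $Y_0$ be given by Corollary \ref{cor-small}, and let $x$ be large in terms of $\eps$. Let $K$ be the integer with $x^{\kappa+\eps}\leq2^K<2x^{\kappa+\eps}$. By a \emph{dyadic arc} we mean one of the closed intervals obtained by dividing $[D,2D]$ into $2^j$ equal parts, for some $0\leq j\leq K$. Every dyadic arc satisfies $m(J)\leq1$ and
\begin{equation}\label{m-upper}
m(J)\leq\kappa+2\eps.
\end{equation}

\begin{defin}
A dyadic arc $J$ is \emph{algebraic} if $\|G\|_J<1$ for some irreducible polynomial $G\in V_{Y_0}$. It is a \emph{major arc} if it is algebraic and is not contained in a longer algebraic dyadic arc.
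\end{defin}

By Corollary \ref{cor-small}, all the shortest dyadic arcs are algebraic. The major arcs therefore cover $[D,2D]$. By maximality their interiors are disjoint, so
\begin{equation}\label{partition}
\sum_{J\text{ major}}x^{-m(J)}=1.
\end{equation}
It remains to bound the number of points over a major arc in proportion to its length.

\begin{prop}\label{prop-major}
Every major arc $J$ satisfies $N(J)\ll_\eps x^{\kappa+4\eps-m(J)}$.
\end{prop}
\begin{proof}
Let $G\in V_{Y_0}$ be irreducible with $\|G\|_J<1$, and let $t$ be its weight. By (\ref{short1}),
\begin{equation}\label{ell-rho}
\ell\leq\rho^2+\mathcal O_\eps(1/\log x).
\end{equation}
In particular $m>0$, and $J$ is one half of a dyadic arc $J'$. Since $J'$ is not algebraic, we have $\|G\|_{J'}\geq1$. Lemma \ref{lem-norms}(ii) now gives
\[
1\ll_\eps\|G\|_J<1.
\]
Thus Proposition \ref{prop-curve} applies whenever $G$ depends on $a$. By (\ref{m-upper}), the needed estimate holds as soon as $N(J)\ll_\eps x^{2\eps}$. Recall that $G$ vanishes at all integer points of $R(J)$, and that at most two of them have the same $d$. We distinguish four cases.

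\medskip\noindent\emph{Case 1: $G$ does not depend on $a$.} There are $\mathcal O_\eps(1)$ possible values of $d$, and $N(J)\ll_\eps1$.

\medskip\noindent\emph{Case 2: $G=P(d)a+Q(d)$, with $P$ not constant.} Since $G$ is irreducible, $Q\neq0$ and $P,Q$ are coprime in $\Q[d]$. Their resultant is a non-zero integer, of size at most $x^{\mathcal O_\eps(1)}$ by Lemma \ref{lem-norms}(iii). At an integer point of the curve, $P(d)$ divides $Q(d)$, and hence it divides the resultant. By the divisor bound there are $\mathcal O_\eps(x^\eps)$ possible values of $P(d)$, each attained for $\mathcal O_\eps(1)$ values of $d$. Thus $N(J)\ll_\eps x^\eps$.

\medskip\noindent\emph{Case 3: $G=qa+Q(d)$, with $q$ a non-zero integer.} By (\ref{short2}), the exponent $\sigma$ in Proposition \ref{prop-curve} is $\mathcal O_\eps(1/\log x)$. Again $N(J)\ll_\eps x^\eps$.

\medskip\noindent\emph{Case 4: $G$ has degree at least $2$ in $a$.} If $\rho\geq1$, then $\sigma=0$ and $N(J)\ll_\eps x^\eps$. Let $\rho<1$. Since $t\geq2\alpha$, we have $\sigma\leq\delta(1-\rho)$. Using (\ref{rho}) and then (\ref{ell-rho}), we obtain
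\[
\ell(m+\sigma)\leq\alpha\delta\rho^2+\ell\delta(1-\rho)\leq\rho^2\delta(\alpha+1-\rho)+\mathcal O_\eps(1/\log x).
\]
Now $k\delta=1-\alpha$, and the inequality between the arithmetic and geometric means gives
\[
\rho^2\delta(\alpha+1-\rho)=\frac{\rho^2}{k}(1-\alpha)(\alpha+1-\rho)\leq\frac{\rho^2(2-\rho)^2}{4k}\leq\frac1{4k}.
\]
Therefore $m+\sigma\leq\kappa+\mathcal O_\eps(1/\log x)$, and Proposition \ref{prop-curve} yields $N(J)\ll_\eps x^{\kappa+\eps-m}$.
\end{proof}

Proposition \ref{prop-major} and (\ref{partition}) give
\[
N([D,2D])\leq\sum_{J\text{ major}}N(J)\ll_\eps x^{\kappa+4\eps}.
\]
Since $\kappa=\frac1{4k(1-\theta)}$ and $\eps$ is arbitrarily small, Theorem \ref{thm-count} is proven. By Section \ref{sec-reduction}, so are the Main Theorem and its Corollary.

\begin{remark}
The exponent $\theta_k$ is decided by the divisors $d\asymp x^{1/(2k)}$, for which $\alpha\delta=\frac1{4k}$. In this range the condition $\rho>1$, under which Proposition \ref{prop-volume} produces a small polynomial, requires more than $x^\kappa$ arcs. The treatment of the auxiliary curves costs only a factor $x^{\mathcal O(\eps)}$. To go below $\theta_k$ along these lines one would therefore have to improve the construction of Section \ref{sec-volume}.
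\end{remark}

\appendix
\section{The Proofs of Lemmata \ref{lem-norms} and \ref{lem-fewnomial}}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lem-norms}]
Let $E=k\lfloor4kY\rfloor$. To $F=\sum F_{ij}a^id^j\in V_Y$ we associate
\begin{equation}\label{star}
F^*(n,d)=\left(\frac dD\right)^EF(nd^{-k},d)=D^{-E}\sum_{i,j}F_{ij}\,n^id^{\,E+j-ki},
\end{equation}
which is a polynomial of degree $\mathcal O(Y)$. Let $d_0$ be the left endpoint of $J$ and set
\[
\widetilde F(\xi,\xi')=F^*(x+H\xi,\ d_0+|J|\xi').
\]
Since $1\leq(d/D)^E\leq2^E$ on $[D,2D]$, we have
\[
\|F\|_J\asymp_Y\max_{[0,1]^2}|\widetilde F|,\hspace{1cm}\|FG\|_J\asymp_Y\max_{[0,1]^2}|\widetilde F\widetilde G|,\hspace{1cm}\|F\|_{J'}\leq\max_{[0,1]\times[-1,2]}|\widetilde F|.
\]
The pairs of polynomials of bounded degree whose maximum modulus on $[0,1]^2$ equals $1$ form a compact set. On this set, the maximum modulus of the product is continuous and positive, and hence bounded below. This gives (i). Part (ii) holds because all norms on a finite-dimensional space are equivalent.

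For the same reason, $\|F\|_J\leq1$ implies that the coefficients of $\widetilde F$ are $\mathcal O_Y(1)$. The substitution $\xi=(n-x)/H$, $\xi'=(d-d_0)/|J|$ has coefficients $\mathcal O(x)$, so the coefficients of $F^*$ are at most $x^{\mathcal O_Y(1)}$. Distinct pairs $(i,j)$ give distinct monomials in (\ref{star}), and (iii) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-fewnomial}]
We may assume that $E$ is an integer. Markov's inequality for the polynomial $z^Eg(z)$ on $I$ shows that
\[
\sup_I|zg'(z)|\ll_E|I|^{-1}\sup_I|g|.
\]
The function $zg'(z)=\sum_{s\in S}sb_sz^s$ has the same form as $g$, so this estimate can be iterated. Fixing $z_0\in I$, we get
\[
\Big|\sum_{s\in S}s^i\,b_sz_0^s\Big|\ll_E|I|^{-(|S|-1)}\sup_I|g|\hspace{.6cm}\mbox{for $0\leq i\leq|S|-1$},
\]
with the convention $0^0=1$. The Vandermonde matrix $(s^i)$ has integer entries of size $\mathcal O_E(1)$ and non-zero determinant, so its inverse has entries $\mathcal O_E(1)$. Each $|b_s|z_0^s$ therefore satisfies the same bound. Since $z_0^s\geq2^{-E}$, the lemma is proven.
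\end{proof}

\end{document}
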